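\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bH}{\mathbf{H}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{ex}[equation]{Example}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\title[Fourier decay and small cap sums]{On Fourier decay of fractal measures and small cap exponential sums in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
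\keywords{Fourier decay, moment curve, small caps, Riesz energy, entropy}

\begin{document}

\begin{abstract}
For all $d\ge2$ and $p\ge2$, we find the optimal $L^p$-decay of the Fourier transform of a Frostman measure on a nondegenerate curve in $\R^d$, when the measure is either almost regular or well-spaced. The second case proves the small cap conjecture of Demeter, Guth and Wang for the moment curve in every dimension.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $d\ge2$, and let $\gamma\in C^{d+1}([0,1];\R^d)$ satisfy the nondegeneracy condition
\begin{equation}\label{nondeg}
\det\big(\gamma'(\theta),\dots,\gamma^{(d)}(\theta)\big)\ne0,\quad\theta\in[0,1].
\end{equation}
The model is the moment curve $(\theta,\theta^2,\dots,\theta^d)$. We identify a complex measure $\sigma$ on $[0,1)$ with its image under $\gamma$. Thus, with $e(u)=e^{2\pi iu}$,
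\[\hat\sigma(x)=\int e(x\cdot\gamma(\theta))\,d\sigma(\theta),\quad x\in\R^d.\]
Below, $|\cdot|_r$ is the $r$-covering number and $\fint$ is an average.

\begin{definition}
Let $0<s\le\bar s\le1$ and $R,C\ge1$. We call $\sigma$ an $(R,s,\bar s,C)$-measure if, for all intervals $I$ and all $R^{-1}\le r\le|I|\le1$,
\[|\sigma|(I)\le C|I|^s\quad\text{and}\quad|\operatorname{spt}\sigma\cap I|_r\le C(|I|/r)^{\bar s}.\]
\end{definition}

The first inequality is the $s$-Frostman condition down to scale $R^{-1}$. The second one is no restriction when $\bar s=1$. We study the following problem.

\begin{question}\label{qt}
Let $\sigma$ be an $s$-Frostman measure on the curve, and let $p\ge2$. How fast must $\fint_{B(R)}|\hat\sigma|^p$ decay as $R\to\infty$?
\end{question}

For $d=2$, Orponen \cite{Or} conjectured the exponent $\min\{3s,1+s\}$. It was obtained for $p=6$ and $s\ge2/3$ by Orponen--Puliatti--Py\"or\"al\"a \cite{OPP} on the parabola and by Yi \cite{Yi} on general curves, and for large $p$ by Orponen--Py\"or\"al\"a--Yi \cite{OPY}. For $p=6$ and $s<2/3$, O'Regan--Wu--Yi \cite{OWY} have the exponent $5s/2$. For $d\ge3$ the question is classical when $\sigma$ is smooth \cite{ACK,BGGIST}. For fractal measures, the closest result we know is the flattening theorem of Algom--Khalil \cite{AK} for self-similar measures.

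We answer Question \ref{qt} for all $d$ and $p$ in two opposite cases, both familiar from the Furstenberg set problem. The first is the almost regular case. Define
\[\mathfrak d(s,p):=\min_{0\le b\le1}\Big\{(p-1)sb+\sum_{j=1}^d\min\{js,1\}\,(1-jb)_+\Big\}.\]

\begin{thm}\label{main}
Let $s\in(0,1]$, $\bar s=\max\{s,1/d\}$, $p\ge2$ and $\epsilon>0$. There are $\eta>0$ and $R_0$ such that every $(R,s,\bar s,R^\eta)$-measure with $R\ge R_0$ satisfies
\[\fint_{B(R)}|\hat\sigma|^p\le R^{-\mathfrak d(s,p)+\epsilon}.\]
For the moment curve, the exponent $\mathfrak d(s,p)$ is optimal for all $s$ and $p$.
\end{thm}

This covers all Ahlfors regular measures, and all Frostman measures carried by a set of Assouad dimension at most $1/d$. The largest value of the exponent is
\[\mathfrak d(s,p)=\sum_{j=1}^d\min\{js,1\},\quad\text{reached exactly for }\ p\ge1+\sum_{j=1}^dj\min\{j,1/s\}.\]
For $d=2$ we have $\mathfrak d(s,p)=\min\{ps/2,3s,1+s\}$. For $d=3$ and $s\le1/3$ we have $\mathfrak d(s,p)=s\min\{p/2,1+p/3,6\}$. For $s=1$ the threshold for $p$ is the exponent $(d^2+d+2)/2$ of \cite{ACK}.

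The second case is that of $N$ well-spaced atoms of mass $1/N$. Such a measure is $s$-Frostman down to scale $R^{-1}$ when $N=R^s$. Here no regularity is assumed, and we can average over boxes. Fix $L_1\ge\dots\ge L_d>0$ with $L_1\ge1$, such that
\begin{equation}\label{box}
\text{either $\gamma$ is the moment curve, or $L_1=\dots=L_d$.}
\end{equation}
Write $\bB=\prod_{j=1}^d[-N^{L_j},N^{L_j}]$ and $\ell_j=\min\{j,L_j\}$.

\begin{thm}\label{main2}
Let $\Lambda\subset[0,1)$ be $N^{-1}$-separated, and let $|c_\theta|\le1$. For all $p\ge2$ and $\epsilon>0$,
\[\fint_{\bB}\Big|\sum_{\theta\in\Lambda}c_\theta\,e(x\cdot\gamma(\theta))\Big|^pdx\lesssim_\epsilon N^\epsilon\Big(N^{p/2}+\max_{0\le b\le1}N^{p-(p-1)b-\sum_j(\ell_j-jb)_+}\Big).\]
For the moment curve, this is optimal up to the factor $N^\epsilon$.
\end{thm}

\subsection{Examples}
The optimality claims follow from the next two examples, in which $\gamma$ is the moment curve. Both use that, for $p\ge2$ and any functions $f_\tau$, a random choice of signs gives
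\begin{equation}\label{signs}
\int\Big|\sum_\tau\pm f_\tau\Big|^p\ge\sum_\tau\int|f_\tau|^p.
\end{equation}

\begin{ex}[Almost regular case]\label{ex-1}\upshape
Let $R=2^n$ with $n=P^2$. Let $I_u$ be the set of positive integers whose residue modulo $P$ is less than $uP$. Let $\sigma$ be the law of $\sum_{i\in I_s}\varepsilon_i2^{-i}$, with independent fair digits $\varepsilon_i\in\{0,1\}$. At least $sm-1$ of the first $m$ positive integers lie in $I_s$, and any $m\le n$ consecutive ones contain $sm+O(P)$ elements of $I_s$. So $\sigma$ is $s$-Frostman with an absolute constant, and it is an $(R,s,s,R^{o(1)})$-measure.

Fix $b\in[0,1]$. Split $\sigma$ into $R^{sb+o(1)}$ pieces $\sigma_\tau$ of equal mass, according to the first $n'=\lfloor bn\rfloor$ digits. Up to a bounded affine map, each piece lives on points $\gamma(\vartheta)$ where $\vartheta$ has digits only in $I_s\cap(n',\infty)$. For fixed $m$, a sum of $m$ numbers $\vartheta^j$ has the form $\sum c_i2^{-i}$, with integers $0\le c_i\le mi^j$ that vanish unless $i\in I_{js}$ and $i>jn'$. Each block of $P$ indices up to $n$ contributes $O(n^j2^{\min\{js,1\}P})$ values. Hence the support of $\sigma_\tau^{*m}$ is covered by $R^{S+o(1)}$ balls of radius $R^{-1}$, where $S=\sum_j\min\{js,1\}(1-jb)_+$.

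By Plancherel and Cauchy--Schwarz,
\[\fint_{B(R)}|\hat\sigma_\tau|^{2m}\ge R^{-S-o(1)}\|\sigma_\tau\|^{2m}.\]
As $|\hat\sigma_\tau|\le\|\sigma_\tau\|$, the same holds with any $p\le2m$ in place of $2m$. By \eqref{signs}, some $\sum\pm\sigma_\tau$ has $p$-th moment at least $R^{-(p-1)sb-S-o(1)}$. So does its positive or its negative part.
\end{ex}

\begin{ex}[Well-spaced case]\upshape
Let $\Lambda=N^{-1}\mathbb Z\cap[0,1)$. Random signs give the term $N^{p/2}$. For the other term, split $\Lambda$ into $\sim N^b$ blocks of length $\sim N^{-b}$. The sum over the block starting at $\theta$, with $c\equiv1$, has size $\sim N^{1-b}$ whenever each $x\cdot\gamma^{(j)}(\theta)/j!$ is within a small multiple of $N^{jb}$ of $N^j\mathbb Z$. This happens on a proportion $\gtrsim N^{-\sum_j(\ell_j-jb)_+}$ of $\bB$. Now use \eqref{signs}.
\end{ex}

\subsection{Applications}
The first application is the small cap conjecture of Demeter--Guth--Wang \cite[Conjecture 2.6]{DGW}.

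\begin{cor}\label{cor-DGW}
Let $d\ge2$, $0\le\beta\le d-1$, $p\ge2$ and $|c_k|\le1$. Then
\[\int_{[0,1]^{d-1}\times[0,N^{-\beta}]}\Big|\sum_{k=1}^Nc_k\,e(k\xi_1+\dots+k^d\xi_d)\Big|^pd\xi\lesssim_\epsilon N^\epsilon\big(N^{\frac p2-\beta}+N^{p-\frac{d(d+1)}2}\big).\]
\end{cor}
\begin{proof}
By H\"older's inequality and the trivial bound, it suffices to treat $p=d(d+1)-2\beta$. We may drop the term $k=N$. Put $x_j=N^j\xi_j$. By periodicity, the integral is $\lesssim N^{-\beta}$ times the average in Theorem \ref{main2} with $(L_j)=(d,\dots,d,d-\beta)$. Here $\sum\ell_j=p/2$. Also $p-1\ge d(d+1)/2$, since $(d-1)(d-2)\ge0$. So $(p-1)b+\sum(\ell_j-jb)_+\ge p/2$ for all $b$, and the average is $\lesssim N^{p/2+\epsilon}$.
\end{proof}

The case $\beta=0$ is Vinogradov's mean value theorem, due to Bourgain--Demeter--Guth \cite{BDG} and Wooley \cite{Wo}. The case $d=2$ and part of $d=3$ are in \cite{DGW}, and Guth--Maldague \cite{GM} completed $d=3$. To our knowledge the conjecture was open for every $d\ge4$; see \cite{Gl} for recent work in $\R^4$.

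The second application concerns the Riesz energy $\mathrm I_u(\nu)=\iint|x-y|^{-u}\,d\nu\,d\nu$ of convolutions, which is the subject of \cite{Yi} for $d=2$.

\begin{cor}
Let $E\subset[0,1)$ be compact with $\dim_{\mathrm H}E=s>0$. Assume that $E$ has packing dimension $s$, or Assouad dimension at most $1/d$. For every $n\ge1$ and $0<u<\mathfrak d(s,2n)$, there is a probability measure $\sigma$ on $\gamma(E)$ with $\mathrm I_u(\sigma^{*n})<\infty$. In particular, the $n$-fold sumset of $\gamma(E)$ has Hausdorff dimension at least $\mathfrak d(s,2n)$.
\end{cor}
\begin{proof}
Take an $(s-\eta)$-Frostman measure $\nu$ on $E$. In the first case, restrict it to a compact set $F$ of positive measure on which $\nu(B(\theta,r))\gtrsim r^{s+\eta}$ for $r\le1$. Then $|F\cap I|_r\lesssim|I|^{s-\eta}r^{-s-\eta}$. In both cases we obtain an $(R,s,\bar s,R^{3\eta})$-measure for all large $R$. Apply Theorem \ref{main} with $p=2n$ and use $\mathrm I_u(\sigma^{*n})=C\int|\hat\sigma|^{2n}|x|^{u-d}\,dx$.
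\end{proof}

\subsection{Proof ideas}
Take $x$ at random from a level set of $\hat\sigma$, and take $\theta$ at random among the frequencies responsible for $\hat\sigma(x)$. We record the joint entropy of $\theta$ and of the numbers $x\cdot\gamma^{(j)}(\theta)$, each at its own scale. In the limit this is a submodular Lipschitz function $H$ of $d+1$ variables.

Local $L^2$-orthogonality shows that $x\cdot\gamma'(\theta)$ lacks entropy. On a short interval, $x\cdot\gamma^{(j)}(\theta)$ looks like a line with slope $x\cdot\gamma^{(j+1)}$. So the planar Furstenberg set theorem passes a lack of entropy from $j$ to $j+1$. The difficulty is that each $j$ requires a different face of the domain of $H$, so these inequalities cannot be chained directly. Our main observation, Lemma \ref{rigid}, is that submodularity forces $H$ to have a linear tangent along the common edge of these faces. There all $d-1$ inequalities hold together. We then integrate them along a suitable staircase. No decoupling theorem is used.

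Several ingredients are borrowed. Submodular multi-parameter branching functions come from Cohen--Pohoata--Zakharov \cite{CPZ}. Passing to tangents of entropy is in the spirit of Hochman--Shmerkin \cite{HS}. Gaining one derivative at a time resembles the lower degree decoupling in \cite{GLYZ}. Lemma \ref{sieve} is the Hal\'asz--Montgomery duality argument, and \eqref{def-D} is a form of Massey's directed information.

We do not settle Question \ref{qt} for arbitrary Frostman measures. For those, Example \ref{ex-1} shows that $\mathfrak d(s,p)$ cannot be beaten, and we expect the following.

\begin{conjecture}
Theorem \ref{main} holds with $\bar s=1$.
\end{conjecture}

We also stress that optimality in Theorem \ref{main} refers to the stated class, whose constants may grow like $R^\eta$. A fixed Ahlfors regular measure can decay faster; see \cite{AO}, and \cite{OS} for related sumset estimates in the plane.

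\subsection{Outline of the paper}
Section \ref{sec2} reduces both main theorems to Theorem \ref{linear} and constructs $H$. Section \ref{sec3} proves the local inequality for $H$. Section \ref{sec4} contains the Fourier analysis and the proof of Theorem \ref{linear}.

\section{Preliminary}\label{sec2}

\subsection{Notations and definitions}
Implicit constants may depend on $\gamma$ and on the fixed exponents. A nonempty bounded set $E$ is a $(\rho,t,C)$-set if $|E\cap B(x,r)|_\rho\le Cr^t|E|_\rho$ for all $x$ and $\rho\le r\le1$. Our only deep input is the theorem of Ren--Wang \cite[Theorem 4.1]{RW}, which builds on Orponen--Shmerkin \cite{OS23}. After point-line duality it reads as follows.

\begin{thm}\label{RW}
Let $c\in(0,1]$, $t\in(0,2]$ and $\epsilon>0$. There is $\eta>0$ such that the following holds for small $\rho$. Let $E\subset[-1,1]^2$ be a $(\rho,t,\rho^{-\eta})$-set, and for $(u,v)\in E$ let $T_{u,v}\subset[0,1]$ be a $(\rho,c,\rho^{-\eta})$-set. Then
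\[\big|\{(\vartheta,u+\vartheta v):(u,v)\in E,\ \vartheta\in T_{u,v}\}\big|_\rho\ge\rho^{-\min\{c+t,\frac{3c+t}2,c+1\}+\epsilon}.\]
\end{thm}

\subsection{Reduction to a weighted estimate}
We keep the notation $\bB$, $\ell_j$ and the assumption \eqref{box}.

\begin{thm}\label{linear}
Let $0<s\le\bar s\le1$, and assume one of the following:
\[\textup{(R)}\ \ L_1=\dots=L_d=1,\qquad\qquad\textup{(W)}\ \ s=\bar s=1.\]
Let $\omega_1=1$ and $0\le\omega_j\le\bar\omega_j:=\min\{j,1/\bar s\}$. Put $\kappa=s\sum_j\omega_j\ell_j$, and let
\begin{equation}\label{p-cond}
p\ge1+\sum_jj\omega_j,\qquad p\ge2\sum_j\omega_j\ell_j.
\end{equation}
For every $\epsilon>0$ there is $\eta>0$ such that, for large $N$, every $(N,s,\bar s,N^\eta)$-measure satisfies $\fint_\bB|\hat\sigma|^p\le N^{-\kappa+\epsilon}$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Fix $p\ge2$. Raise $\omega_1,\omega_2,\dots$ one after another from $0$ to $\bar\omega_j$, and stop as soon as one of the conditions \eqref{p-cond} becomes an equality. Since $p\ge2$, we get $\omega_1=1$. We claim that
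\begin{equation}\label{LP}
\sum_j\omega_j\ell_j\ge\min\Big\{\frac p2,\ \min_{0\le b\le1}\Big[(p-1)b+\sum_j\bar\omega_j(\ell_j-jb)_+\Big]\Big\}.
\end{equation}
This is clear if the second condition stopped us. If nothing stopped us, take $b=0$. If the first condition stopped us at index $k$, take $b=\ell_k/k$. As $\ell_j/j$ is nonincreasing, the bracket then equals $\sum\omega_j\ell_j$.

For Theorem \ref{main}, use case (R) with $N=R$. Here $s\bar\omega_j=\min\{js,1\}$, and the bracket equals $p/2$ at $b=1/2$. So \eqref{LP} gives $\kappa\ge\mathfrak d(s,p)$. For Theorem \ref{main2}, use case (W) with $\sigma=N^{-1}\sum c_\theta\delta_\theta$.
\end{proof}

\subsection{Entropy functions}
Call $w=(b;a)\in\R\times\R^d$ \emph{admissible} if
\[0\le a_j-a_{j+1}\le b,\quad1\le j<d.\]
We write $e_0,\dots,e_d$ for the standard basis, with $e_0$ in the $b$-direction, and $\vee,\wedge$ for the coordinatewise maximum and minimum. Admissible points are closed under $\vee$.

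Let $\theta_b=N^{-b}\lfloor N^b\theta\rfloor$. Let $\cP(w)$ be the partition of $\bB\times[0,1)$ by the values of
\[\theta_b\quad\text{and}\quad\big\lfloor N^{a_j}\,x\cdot\gamma^{(j)}(\theta_b)\big\rfloor,\quad1\le j\le d.\]
By \eqref{nondeg} and Taylor's formula, admissible points have the following stability property.
\begin{itemize}
\item[(S)] Suppose $|x\cdot\gamma^{(j)}(\theta)|\lesssim N^{-a_j}$ for all $j\le d$. Then $|x|\lesssim N^{-a_d}$, and the same bounds hold at every $\theta'$ with $|\theta'-\theta|\lesssim N^{-b}$.
\end{itemize}

Call two partitions \emph{equivalent} if every atom of either one meets $O(1)$ atoms of the other. By (S), once $\theta_{b'}$ is known for some $b'\ge b$, we may use $\theta_{b'}$ as the base point in $\cP(b;a)$, up to equivalence. Comparing grids at the same base point, we get for admissible $w,w'$:
\begin{itemize}
\item[(P1)] $\cP(w)\vee\cP(w')$ is equivalent to $\cP(w\vee w')$;
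\item[(P2)] each atom of $\cP(w)$ meets $O(N^{\|w'-w\|_1})$ atoms of $\cP(w')$.
\end{itemize}

For a probability measure $\PP$, the \emph{information} of a partition is the random variable $-\log_N\PP(\text{atom containing }(x,\theta))$. Its mean is the Shannon entropy $\bH$, in base $N$. If each atom of one partition meets at most $C$ atoms of another, then the second information exceeds the first by more than $\log_N(C/\zeta)$ with probability at most $\zeta$. So equivalent partitions have the same information up to $o(1)$, in probability.

\begin{lemma}\label{limit}
Let $N\to\infty$ along a sequence, with a probability measure on $\bB\times[0,1)$ for each $N$. After passing to a subsequence and conditioning on events of probability $N^{-o(1)}$, the information of $\cP(w)$ converges to a constant $H(w)$, in probability and in mean, for every admissible $w$. The function $H$ is nondecreasing and $1$-Lipschitz for $\|\cdot\|_1$. Moreover, if $w,w',w\wedge w'$ are admissible, then
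\begin{equation}\label{submod}
H(w\vee w')+H(w\wedge w')\le H(w)+H(w').
\end{equation}
\end{lemma}
\begin{proof}
Enumerate the rational admissible points $w_1,w_2,\dots$. As $\cP(w_i)$ has $N^{O_i(1)}$ atoms, its information is $O_i(1)$ outside an event of probability $N^{-1}$. Let $k\to\infty$ slowly with $N$. Pigeonhole an event $\Omega$ of probability $N^{-o(1)}$ on which each of the first $k$ informations lies in a fixed interval of length $1/k$.

The atoms $A$ with $\PP(A\mid\Omega)<\zeta\PP(A)$ have total conditional probability at most $\zeta$, and always $\PP(A\mid\Omega)\le N^{o(1)}\PP(A)$. So conditioning on $\Omega$ changes these informations by $o(1)$, in probability. A diagonal argument gives convergence at each $w_i$, and (P2) extends it to all $w$. The bound on the number of atoms gives convergence in mean. The remaining claims follow from (P1), (P2) and the submodularity of Shannon entropy.
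\end{proof}

We use \eqref{submod} in this form: an increment of $H$ in one coordinate can only grow when other coordinates are lowered, provided the four points are admissible.

Let $h(b)=\lim\bH(\theta_b)=H(b;-L_1,\dots,-L_1)$. By \eqref{box} we have $|x\cdot\gamma^{(j)}|\lesssim N^{L_j}$ on $\bB$. Therefore
\begin{equation}\label{trunc}
H(b;a)\le h(b)+\sum_j(L_j+a_j)_+,\quad\text{and $H$ is constant in $a_j$ for $a_j\le-L_j$.}
\end{equation}

\section{A local inequality}\label{sec3}
Consider the cone and its two-dimensional edge
\[\mathcal C=\{\xi\in\R^{1+d}:\xi_j-\xi_{j+1}\le\xi_0\text{ for }1\le j<d\},\]
\[\Sigma=\{\xi\in\R^{1+d}:\xi_j-\xi_{j+1}=\xi_0\text{ for }1\le j<d\}.\]
Near a point $w=(b;a)\in\Sigma$ with $b>0$, the admissible set coincides with $w+\mathcal C$.

\subsection{Linear tangents}
\begin{lemma}\label{rigid}
Let $F$ be Lipschitz on $\mathcal C$ and linear on $\Sigma$. Assume that $\partial_i\partial_kF\le0$ for $i\ne k$, as distributions in the interior of $\mathcal C$. Then some linear function is a locally uniform limit of functions $F(\cdot+v)-F(v)$ with $v\in\Sigma$.
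\end{lemma}
\begin{proof}
Let $\mathcal O$ be the closure of this family of translates. It is compact and invariant under the same translations, and all its elements satisfy the hypotheses.

For $j=d,d-1,\dots,1$ we find an element of $\mathcal O$ with $\partial_i\partial_kF=0$ whenever $k\ge j$ and $i\ne k$. Suppose that $F\in\mathcal O$ has this property for all $k>j$. Let $v=(1;j-1,j-2,\dots,j-d)\in\Sigma$. Then
\begin{equation}\label{mixed}
\partial_v\partial_jF=\partial_0\partial_jF+\sum_{1\le i<j}(j-i)\,\partial_i\partial_jF\le0.
\end{equation}
So for every test function $\phi\ge0$ supported in the interior, the function $t\mapsto\int\partial_jF(\xi+tv)\phi(\xi)\,d\xi$ is monotone. It is also bounded, so it has a limit at $+\infty$.

Replace $F$ by a subsequential limit of its translates by $tv$, as $t\to+\infty$. For the new $F$ the function above is constant, so $\partial_v\partial_jF=0$. All terms in \eqref{mixed} have the same sign, hence all of them vanish. The identities for $k>j$ are preserved. This completes the induction step.

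At the end all mixed derivatives vanish. Since $\mathcal C$ is convex, $F(\xi)=\sum_{i=0}^dF_i(\xi_i)$ with Lipschitz functions $F_i$ on $\R$. Restricting to $\Sigma$, we see that
\[F_0(b)+\sum_{j=1}^dF_j\big(u-(j-1)b\big)\]
is linear in $(u,b)$. Fix $j\ge1$ and apply $\partial_u\prod_{1\le i\le d,\,i\ne j}(\partial_b+(i-1)\partial_u)$. This operator has order $d\ge2$, so it kills linear functions. It also kills every term except the $j$-th. Thus $F_j^{(d)}=0$. A Lipschitz polynomial is affine, so $F_1,\dots,F_d$ are affine, and then so is $F_0$.
\end{proof}

\subsection{Applying the planar theorem}
Let $H$ be as in Lemma \ref{limit}. Let $w\in\Sigma$, with $b>0$, be a point where $H|_\Sigma$ is differentiable. Let $F$ be a locally uniform limit of $r^{-1}(H(w+r\xi)-H(w))$ on $\mathcal C$, along a sequence $r\to0$. By \eqref{submod}, Lemma \ref{rigid} applies to $F$. It gives a linear function
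\[\mathcal L(\xi)=c\,\xi_0+g_1\xi_1+\dots+g_d\xi_d,\qquad c,g_j\in[0,1],\]
which agrees with the differential of $H|_\Sigma$ on $\Sigma$. We call $\mathcal L$ a \emph{linear tangent} at $w$.

\begin{proposition}\label{local}
Let $1\le j<d$. If a linear tangent has $c>0$ and $g_j<1$, then $g_{j+1}\le(g_j-c)_+$.
\end{proposition}
\begin{proof}
We may assume $g_{j+1}>0$. Put $t=g_j+g_{j+1}$. Fix $\epsilon>0$, and let $\zeta>0$ be much smaller than $\epsilon$ and than the number $\eta$ in Theorem \ref{RW}.

\textbf{Step 1: moving to the $j$-th face.} By construction, there are $w'\in\Sigma$ close to $w$ and a small $r>0$ such that $r^{-1}(H(w'+r\xi)-H(w'))$ is within $\zeta$ of $\mathcal L(\xi)$ on any prescribed bounded part of $\mathcal C$. Moving from $w'$ by $O(r)$, we find a point $(b;a)$ with $b>2r$ and
\[a_j-a_{j+1}=b,\qquad a_i-a_{i+1}=b-r\quad(i\ne j).\]
For $\mu,\nu\in[0,1]$, the points
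\[w_{\mu,\nu}=\big(b+\nu r;\,a+\mu r(e_j+e_{j+1})\big),\qquad w_*=(b+r;\,a+re_j)\]
are admissible. Up to errors $O(\zeta r)$,
\begin{equation}\label{incr}
H(w_{\mu,\nu})-H(b;a)=(t\mu+c\nu)r,\qquad H(w_*)-H(b;a)=(c+g_j)r.
\end{equation}

\textbf{Step 2: planar coordinates.} Let $\rho=N^{-r}$. In each atom of $\cP(b;a)$ fix a point $x_0$, and define $\vartheta=N^b(\theta-\theta_b)$ and
\[u=N^{a_j}(x-x_0)\cdot\gamma^{(j)}(\theta_b),\qquad v=N^{a_{j+1}}(x-x_0)\cdot\gamma^{(j+1)}(\theta_b).\]
We claim that
\begin{equation}\label{taylor}
N^{a_j}(x-x_0)\cdot\gamma^{(j)}(\theta)=u+\vartheta v+O(\rho).
\end{equation}
Indeed, by (S), $|(x-x_0)\cdot\gamma^{(j+2)}|$ is $O(N^{-a_j+2b-r})$ near $\theta_b$ if $j+2\le d$, and it is $O(N^{-a_j+b})$ if $j+1=d$. In both cases Taylor's formula gives \eqref{taylor}.

Refine $\cP(b;a)$ by the $\rho^\mu$-square of $(u,v)$ and the $\rho^\nu$-interval of $\vartheta$. By (P1), the result is equivalent to $\cP(w_{\mu,\nu})$. Next, refine $\cP(b;a)$ by the $\rho$-square of $(\vartheta,u+\vartheta v)$. By \eqref{taylor} and (S), the result is equivalent to $\cP(w_*)$.

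\textbf{Step 3: counting.} Let $\mu,\nu$ range over a finite $\zeta$-net of $[0,1]$ containing $0$ and $1$, and let $N$ be large. By Lemma \ref{limit} and \eqref{incr}, some atom of $\cP(b;a)$ contains an event $\mathcal E$ of conditional probability at least $3/4$ with the following property. The cells from Step 2 that meet $\mathcal E$ have conditional probability $\rho^{t\mu+c\nu+O(\zeta)}$ and $\rho^{c+g_j+O(\zeta)}$, respectively.

Keep the $\rho$-squares of $(u,v)$ in which $\mathcal E$ has relative probability at least $1/2$. They carry probability at least $1/4$. Taking $\nu=0$ shows that they form a $(\rho,t,\rho^{-O(\zeta)})$-set. Taking $\mu=1$ shows that, in each of them, the values of $\vartheta$ on $\mathcal E$ form a $(\rho,c,\rho^{-O(\zeta)})$-set. On the other hand, $(\vartheta,u+\vartheta v)$ visits at most $\rho^{-c-g_j-O(\zeta)}$ squares on $\mathcal E$.

Applying Theorem \ref{RW} and letting $\epsilon\to0$, we get $g_j\ge\min\{t,(c+t)/2,1\}$. Since $g_j<t$ and $g_j<1$, this means $g_j\ge c+g_{j+1}$.
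\end{proof}

\section{Proof of Theorem \ref{linear}}\label{sec4}

\subsection{A large values estimate}
For an interval $\tau$ and a Borel set $S\subset\tau$, define
\[\|\phi\|_\tau^2=\frac1{|\tau|}\int_\tau|\phi|^2+|\tau|\int_\tau|\phi'|^2,\qquad A_\tau^S(x)=\sup_{\|\phi\|_\tau\le1}\Big|\int_S\phi\,e(x\cdot\gamma)\,d\sigma\Big|,\]
and let $A_\tau=A_\tau^\tau$. We have $\|\phi\|_\infty\lesssim\|\phi\|_\tau$, and $\|\phi\|_{\tau'}\lesssim\|\phi\|_\tau$ for $\tau'\subset\tau$. Together with the product rule, this gives:
\begin{itemize}
\item[(A1)] $A_\tau\lesssim|\sigma|(\tau)$, and $A_\tau^S\lesssim\sum A_{\tau'}$ if $S$ is a disjoint union of intervals $\tau'$;
\item[(A2)] $A_\tau(x)\sim A_\tau(x')$ if $|(x-x')\cdot\gamma'|\lesssim|\tau|^{-1}$ on $\tau$.
\end{itemize}

Suppose that $N=K^M$ with $K=2^M$. Let $\tau$ be a $K$-adic interval of length $K^{-m}$, where $1\le m<M$, with left endpoint $\theta_\tau$. A \emph{large cell} for $\tau$ is a cell of the grid with side $K|\tau|^{-1}$ in the coordinate $x\cdot\gamma'(\theta_\tau)$ and side $|\tau|^{-j}$ in $x\cdot\gamma^{(j)}(\theta_\tau)$ for $j\ge2$. Cutting the first side into $K$ equal parts gives $K$ \emph{small cells}. Fix a point $x_Q$ in each large cell $Q$. By (S), for $x\in Q$ we have
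\begin{equation}\label{onQ}
|(x-x_Q)\cdot\gamma''|\lesssim|\tau|^{-2}\quad\text{and}\quad|(x-x_Q)\cdot\gamma'|\lesssim K|\tau|^{-1}\quad\text{on }\tau.
\end{equation}
By (A2), $A_{\tau'}(x)\sim A_{\tau'}(x_Q)$ for each of the $K$ children $\tau'$ of $\tau$.

\begin{lemma}\label{sieve}
Let $S$ be a union of at most $n$ children of $\tau$, each with $A_{\tau'}(x_Q)\le A$. Then the number of small cells in $Q$ containing a point with $A^S_\tau(x)\ge T$ is $\lesssim MKnA^2/T^2$.
\end{lemma}
\begin{proof}
Take such points $x_1,\dots,x_J$ in distinct small cells, so $J\le K$. Put $u=(\theta-\theta_\tau)/|\tau|$ and $k_i=|\tau|(x_i-x_Q)\cdot\gamma'(\theta_\tau)$. Then $|k_i|\le K$, and each unit interval contains $O(1)$ of the $k_i$.

By \eqref{onQ}, $e((x_i-x_Q)\cdot\gamma)$ equals $e(k_iu)$ times a unimodular function with bounded $u$-derivative. So there are $\phi_i$, bounded in $H^1([0,1])$, such that $\Phi(u)=\sum_i\phi_i(u)e(k_iu)$ satisfies
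\[JT\lesssim\Big|\int_S\Phi\,e(x_Q\cdot\gamma)\,d\sigma\Big|\le A\sqrt n\,\Big(\sum_{\tau'}\|\Phi\|_{\tau'}^2\Big)^{1/2}.\]
The last sum, taken over all children, equals $K\int_0^1|\Phi|^2du+K^{-1}\int_0^1|\Phi'|^2du$. Integration by parts gives
\[\Big|\int_0^1\phi_i\overline{\phi_l}\,e((k_i-k_l)u)\,du\Big|\lesssim(1+|k_i-k_l|)^{-1}.\]
Hence $\int|\Phi|^2\lesssim JM$ and $\int|\Phi'|^2\lesssim K^2JM+J^2$. Thus $JT\lesssim A\sqrt{nKJM}$.
\end{proof}

\subsection{From large values to entropy}
For $z,b\ge0$, write
\[y_j=z+(j-1)b,\qquad\ba(z,b)=(-y_1,\dots,-y_d).\]
Then $(b;\ba(z,b))\in\Sigma$.

\begin{proposition}\label{setup}
Suppose that Theorem \ref{linear} fails. Then there are numbers $\lambda,\mu$ with $\mu+p\lambda<\kappa$, a function $H$ as in Lemma \ref{limit}, and a nondecreasing function $\alpha$ on $[0,1]$ with $\alpha(0)=0$, such that the following hold.
\begin{itemize}
\item[(E0)] $H(0;0)\ge\sum_jL_j-\mu$.
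\item[(E1)] If $(b;a)$ is admissible and $b\le b'\le1$, then
\[\alpha(b')-\alpha(b)\le H(b';a)-H(b;a)\le h(b')-h(b)\le\bar s(b'-b).\]
\item[(E2)] If $a=\ba(b,b)$ and $0<r\le\min\{b,1-b\}$, then
\[H(b;a)-H(b+r;a-re_1)\le r-2\big(\alpha(b+r)-\alpha(b)\big).\]
\item[(E3)] If $0\le b\le z\le1$, then $h(z)-h(b)\le\lambda+\alpha(z)-sb$.
\end{itemize}
\end{proposition}
\begin{proof}
There are $\epsilon>0$ and a sequence of $(N,s,\bar s,N^{o(1)})$-measures, with $N\to\infty$, such that $\fint_\bB|\hat\sigma|^p>N^{-\kappa+\epsilon}$. Increasing $N$ by a factor $N^{o(1)}$ and decreasing $\epsilon$, we may assume $N=K^M$ with $K=2^M$. Note that both $K$ and $M^M$ are $N^{o(1)}$.

By dyadic pigeonholing, along a subsequence there are sets $X\subset\bB$ of relative measure $N^{-\mu+o(1)}$ on which $|\hat\sigma|\ge N^{-\lambda-o(1)}$, where $\mu+p\lambda\le\kappa-\epsilon$.

\textbf{Step 1: choosing a random frequency.} Let $x$ be uniform in $X$. We choose nested $K$-adic intervals $\tau_m$ of length $K^{-m}$, with $\tau_0=[0,1)$. Let $\tau_1$ maximise $A_{\tau_1}(x)$, so $A_{\tau_1}(x)\ge|\hat\sigma(x)|/K$.

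Given $\tau=\tau_m$ with $1\le m<M$, let $Q$ be the large cell containing $x$. Rank the children of $\tau$ by decreasing $A_{\tau'}(x_Q)$, with a fixed rule for ties. For $n\in\{1,2,4,\dots,K\}$, let $S_n$ be the union of the children with rank in $[n,2n)$. Let $n_m$ be the least $n$ with
\[A_\tau^{S_n}(x)\ge A_\tau(x)/(M+1).\]
Choose $\tau_{m+1}$ uniformly among the first $n_m$ children. Every child $\tau'\subset S_{n_m}$ then satisfies $A_{\tau'}(x_Q)\lesssim A_{\tau_{m+1}}(x)$. By (A1),
\begin{equation}\label{descent}
A_{\tau_m}(x)\lesssim Mn_mA_{\tau_{m+1}}(x).
\end{equation}
Finally, let $\theta$ be the left endpoint of $\tau_M$.

\textbf{Step 2: pigeonholing.} By \eqref{descent}, all the $A_{\tau_m}(x)$ are of size $N^{O(1)}$. So we can condition on an event of probability $M^{-O(M)}$ on which each $n_m$ is constant and $A_{\tau_m}(x)\sim A_m$, with constants $A_m$. Then we condition further as in Lemma \ref{limit}, which defines $H$. The final event has probability $N^{-o(1)}$, and this gives (E0).

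The relative entropy of the final law with respect to the original one is $o(1)$, in base $N$. By the chain rule, the nonnegative numbers $\log_Nn_m-\bH(\tau_{m+1}\mid x,\tau_m)$ therefore satisfy
\begin{equation}\label{KL}
\sum_{m=1}^{M-1}\big(\log_Nn_m-\bH(\tau_{m+1}\mid x,\tau_m)\big)=o(1).
\end{equation}

Let $\alpha_N$ be the piecewise linear function that vanishes on $[0,1/M]$ and increases by
\[\Delta_m=\log_N\max\{1,A_m/A_{m+1}\}\]
on $[m/M,(m+1)/M]$. By \eqref{descent}, $\Delta_m\le\log_Nn_m+o(1/M)$. So the $\alpha_N$ are uniformly Lipschitz, and we may assume that they converge uniformly to a function $\alpha$. Below we round $b,b',r,z$ to multiples of $1/M$. By (P2), this changes entropies by $o(1)$.

\textbf{Step 3: proof of (E1) and (E3).} By (P1), $H(b';a)-H(b;a)$ is the limit of $\bH(\theta_{b'}\mid\cP(b;a))$. This lies between $\bH(\theta_{b'}\mid x,\theta_b)$ and $\bH(\theta_{b'}\mid\theta_b)$. Now \eqref{KL} gives the first inequality in (E1), and the second is immediate. The third is the covering condition, because every interval that occurs meets $\operatorname{spt}\sigma$.

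By (A1), every interval of length $N^{-z}$ that occurs has $|\sigma|$-mass at least $N^{-\lambda-\alpha(z)-o(1)}$. An interval of length $N^{-b}$ has mass at most $N^{-sb+o(1)}$. Counting subintervals proves (E3).

\textbf{Step 4: proof of (E2).} Fix $\tau_m$ and a large cell $Q$ that occur. The set $S_{n_m}$ is then fixed. By Lemma \ref{sieve} and the trivial bound $K$, the point $x$ visits
\[\lesssim M^3Kn_mN^{-2\Delta_m}\]
small cells of $Q$. Let $b_m=m/M$ and $a^m=a-(b_m-b)e_1$, for $b\le b_m\le b+r$. In the coordinates $j\ge2$, the grid of $\cP(b_m;a^{m+1})$ is at least as fine as that of the large cells. Hence
\[\bH(\cP(b_m;a^m))-\bH(\cP(b_m;a^{m+1}))\le\tfrac1M+\log_Nn_m-2\Delta_m+o(\tfrac1M).\]
By (P1), we also have
\[\bH(\cP(b_{m+1};a^{m+1}))-\bH(\cP(b_m;a^{m+1}))\ge\bH(\tau_{m+1}\mid x,\tau_m)-o(\tfrac1M).\]
Subtract, sum over $b\le b_m<b+r$, and use \eqref{KL}.
\end{proof}

From now on we work with the objects given by Proposition \ref{setup}. We will reach a contradiction by showing that $\mu+p\lambda\ge\kappa$.

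\subsection{A potential}
For $0\le b\le b'\le1$ and $z\ge0$, define
\begin{equation}\label{def-D}
D_z[b,b']=\sup\sum_i\Big(H\big(b_{i+1};\ba(z,b_i)\big)-H\big(b_i;\ba(z,b_i)\big)\Big),
\end{equation}
where the supremum is over partitions $b=b_0<b_1<\dots<b_k=b'$. By \eqref{submod}, the sum grows when the partition is refined or $z$ is increased. So $D_z$ is additive over adjacent intervals and nondecreasing in $z$. By (E1),
\begin{equation}\label{D-bounds}
\alpha(b')-\alpha(b)\le D_z[b,b']\le h(b')-h(b).
\end{equation}
On the triangle $0\le b\le z\le1$, put
\[\Theta(z,b)=2\alpha(z)-D_z[b,z],\qquad G(z,b)=H\big(b;\ba(z,b)\big)-\sum_j(L_j-y_j)_+.\]
The function $G$ is Lipschitz. By (E0) and \eqref{trunc},
\begin{equation}\label{G-ends}
G(0,0)\ge-\mu,\qquad G(z,b)\le h(b).
\end{equation}

By \eqref{D-bounds}, $\Theta$ is $1$-Lipschitz in $b$, and $\Theta(z,b)-\alpha(z)$ is nonincreasing in $z$. By Lebesgue's and Stepanov's theorems, $\Theta$ is differentiable almost everywhere. Write $U=\partial_z\Theta$ and $V=\partial_b\Theta$. Since $\Theta(z,b')-\Theta(z,b)=D_z[b,b']$, wherever the derivatives exist we have
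\begin{equation}\label{UV}
U(z,b)\le\alpha'(z)\le\bar s,\qquad0\le\alpha'(b)\le V(z,b)\le\bar s,
\end{equation}
\begin{equation}\label{mono}
U\text{ is nondecreasing in }b,\qquad V\text{ is nondecreasing in }z.
\end{equation}
For $j\ge2$, let $q_j=\min\{1,U+(j-1)V\}$ if $U,V>0$, and $q_j=0$ otherwise.

\begin{proposition}\label{pde}
At almost every point of the triangle,
\[\partial_zG\ge U+\sum_{j\ge2,\ y_j<L_j}q_j,\qquad\partial_bG\ge V+\sum_{j\ge2,\ y_j<L_j}(j-1)q_j.\]
\end{proposition}
\begin{proof}
\textbf{Step 1: two increments of $H$.} Let $0<b<z<1$, let $a=\ba(z,b)$, and let $r>0$ be small. We claim that
\begin{align}
H(b+r;a)-H(b;a)&\ge\Theta(z-dr,b+r)-\Theta(z-dr,b),\label{inc-b}\\
H(b;a)-H(b;a-re_1)&\le r-\big(\Theta(z+r,b)-\Theta(z,b)\big).\label{inc-z}
\end{align}
For \eqref{inc-b}, note that $a\le\ba(z-dr,b_i)$ for $b_i\in[b,b+r]$. So by \eqref{submod}, each sum defining $D_{z-dr}[b,b+r]$ is at most the left side.

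For \eqref{inc-z}, denote its left side by $E(b)$, with $z$ and $r$ fixed. Take a partition of $[b,z]$, and let $T_i(z)$ be the $i$-th term in \eqref{def-D}. With $a^i=\ba(z,b_i)$, we have the identity
\begin{align*}
E(b_i)={}&\big[H(b_{i+1};a^i)-H(b_{i+1};a^i-re_1)\big]\\
&+\big[H(b_{i+1};a^i-re_1)-H(b_i;a^i-re_1)\big]-T_i(z).
\end{align*}
By \eqref{submod}, the first bracket is at most $E(b_{i+1})$ and the second is at most $T_i(z+r)$. Summing, and then taking the supremum of $\sum T_i(z)$, we get
\[E(b)\le E(z)+D_{z+r}[b,z]-D_z[b,z].\]
In the same way, (E2) and \eqref{submod} give
\[E(z)\le r-2\big(\alpha(z+r)-\alpha(z)\big)+D_{z+r}[z,z+r].\]
Adding these proves \eqref{inc-z}.

\textbf{Step 2: passing to a tangent.} Take an interior point where $G$ and $\Theta$ are differentiable and $y_j\ne L_j$ for all $j$. Let $F$ and $\mathcal L$ be the corresponding blow-up and linear tangent from Section \ref{sec3}. Apply \eqref{inc-b} and \eqref{inc-z} at points within distance $O(r)$ of the given one. This gives
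\[F(v+e_0)-F(v)\ge V,\qquad F(v)-F(v-e_1)\le1-U\]
for every $v\in\Sigma$. Hence $c\ge V$ and $1-g_1\ge U$. If $U,V>0$, then Proposition \ref{local} and induction on $j$ give $1-g_j\ge q_j$ for all $j\ge2$. Otherwise this inequality is trivial.

By \eqref{trunc}, $g_j=0$ when $y_j>L_j$. Therefore
\[\partial_zG=\sum_{y_j<L_j}(1-g_j),\qquad\partial_bG=c+\sum_{y_j<L_j}(j-1)(1-g_j).\]
Since $y_1=z<1\le L_1$, the proposition follows.
\end{proof}

\subsection{Integrating along a staircase}
Call an interior point of the triangle \emph{regular} if $G$ and $\Theta$ are differentiable there and Proposition \ref{pde} holds. Let $Z$ be the set of Lebesgue points $u\in(0,1)$ of $\alpha'$ such that almost every point of the lines $\{z=u\}$ and $\{b=u\}$ in the triangle is regular. A regular point in $Z\times Z$ is \emph{good}. Almost every point of a horizontal or vertical line through a good point is good. By \eqref{UV} and the Lebesgue point property:
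\begin{itemize}
\item[(T)] If $U(z,b)>v$ at a good point, then $V(z,b')>v$ at good points $(z,b')$ with $b'$ arbitrarily close to $z$.
\end{itemize}

Fix a small $\epsilon>0$. A \emph{staircase} is a finite path in the triangle which moves right (in $z$) and up (in $b$), turns only at good points, and starts at a good point with $z<\epsilon$. It is \emph{efficient} if, outside a part of length $O(\epsilon)$, for all $j\ge2$ we have
\[q_j\ge\omega_jU-O(\epsilon)\ \text{ on horizontal segments},\qquad q_j\ge\omega_jV\ \text{ on vertical segments}.\]

\begin{lemma}\label{account}
Let $\Gamma$ be an efficient staircase ending at $(z_*,b_*)$. Suppose that \textup{(E3)} holds with $\lambda_*$ in place of $\lambda$ for all $z\le z_*$. Then
\[\mu+p\lambda_*\ge s\sum_{j=1}^d\omega_j\min\{z_*+(j-1)b_*,L_j\}-O(\epsilon).\]
\end{lemma}
\begin{proof}
Let $b\le z\le z_*$. By \eqref{D-bounds}, $\Theta(z,b)\ge2\alpha(z)-h(z)+h(b)$. The hypothesis gives $\lambda_*\ge0$, $\alpha(z)\ge sz-\lambda_*$ and $h(z)\le\lambda_*+\alpha(z)$. It follows that
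\begin{equation}\label{budget}
\Theta(z,b)\ge sz+sb-2\lambda_*,\qquad\Theta(z,b)-h(b)\ge sz-2\lambda_*.
\end{equation}
Let $\Gamma'$ be an initial part of $\Gamma$, ending at $(z,b)$. Recall that $\Theta$ is Lipschitz in $b$ and that $\Theta-\alpha(z)$ is nonincreasing in $z$. So
\begin{equation}\label{lineint}
\int_{\Gamma'}(U\,dz+V\,db)\ge\Theta(z,b)-O(\epsilon),\qquad\int_{\Gamma'}V\,db\ge\alpha(b)-O(\epsilon).
\end{equation}

For $j\ge2$, let $\Gamma_j$ be the initial part on which $y_j<L_j$, and let $(z,b)$ be its endpoint. By efficiency, \eqref{lineint} and \eqref{budget},
\begin{align*}
\int_{\Gamma_j}q_j\,\big(dz+(j-1)\,db\big)&\ge\omega_j\big(\Theta(z,b)+(j-2)\alpha(b)\big)-O(\epsilon)\\
&\ge\omega_j\big(s\min\{z_*+(j-1)b_*,L_j\}-j\lambda_*\big)-O(\epsilon).
\end{align*}
On the other hand, integrating Proposition \ref{pde} along $\Gamma$ and using \eqref{G-ends} and \eqref{lineint}, we get
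\[h(b_*)+\mu\ge\Theta(z_*,b_*)+\sum_{j\ge2}\int_{\Gamma_j}q_j\,\big(dz+(j-1)\,db\big)-O(\epsilon).\]
Combine these with the second inequality in \eqref{budget}. The total coefficient of $\lambda_*$ is $1+\sum_jj\omega_j\le p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
It remains to construct the staircases. In both cases we start at a good point with $z<\epsilon$.

\textbf{Case (R).} Since $\min\{U,V\}\le\bar s$ and $\omega_j\le\min\{j,1/\bar s\}$, we have
\begin{equation}\label{qmin}
q_j\ge\omega_j\min\{U,V\}.
\end{equation}
Let $v$ be the value of $V$ at the current point. If no good point to its right has $U>v+2\epsilon$, move right to $z=1$ and stop. Otherwise, move right to such a point, chosen within $\epsilon^2$ of the infimum of their positions. Then move up to a good point with $V>v+\epsilon$, again within $\epsilon^2$ of the infimum. Such a point exists by (T). Now repeat.

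The value $v$ grows by at least $\epsilon$ in each round, so there are $O(1/\epsilon)$ rounds. Discard a length $2\epsilon^2$ from each round. By \eqref{mono}, we then have $U\le V+2\epsilon$ almost everywhere on the horizontal segments, and $V\le U$ almost everywhere on the vertical ones. By \eqref{qmin}, the staircase is efficient. Lemma \ref{account}, with $z_*=1$ and $\lambda_*=\lambda$, gives $\mu+p\lambda\ge\kappa-O(\epsilon)$.

\textbf{Case (W).} Now $\omega_j\le1$, and $q_j\ge\max\{U,V\}$ whenever $U,V>0$. So a horizontal move is efficient where $V>0$ or $U\le0$, and a vertical move is efficient where $U>0$.

Let $(z,b)$ be the current point. If no good point $(z',b)$ with $z'\ge z+\epsilon$ has $U>0$, stop. Otherwise, move right to such a point, chosen within $\epsilon$ of the infimum of their positions. Then use (T) to move up to a good point with $V>0$ that lies within $\epsilon$ of the diagonal. Now repeat.

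The process stops, since $z$ grows by at least $\epsilon$ in each round. By \eqref{mono}, $U>0$ on all vertical segments, and $V>0$ on all horizontal segments except possibly the first. On the first one, $U\le0$ outside a set of length $2\epsilon$. So the staircase is efficient. It ends at a point $(z_*,b_*)$ with $z_*-b_*\le\epsilon$.

Put $\lambda_*=z_*-\alpha(z_*)$. By (E1), $z-\alpha(z)$ is nondecreasing. So for $b\le z\le z_*$ we have
\[h(z)-h(b)\le z-b\le\lambda_*+\alpha(z)-b.\]
Since $\min\{jz_*,L_j\}\ge z_*\ell_j$, Lemma \ref{account} gives
\begin{equation}\label{W1}
\mu+p\lambda_*\ge z_*\kappa-O(\epsilon).
\end{equation}
By the stopping rule, $\Theta(1,b_*)\le\Theta(z_*,b_*)+\epsilon\le2\alpha(z_*)+\epsilon$. Therefore
\[2\alpha(1)=\Theta(1,1)\le\Theta(1,b_*)+1-b_*\le2\alpha(z_*)+1-z_*+2\epsilon.\]
Now (E3) with $b=z=1$ yields
\[\lambda\ge1-\alpha(1)\ge\lambda_*+\tfrac12(1-z_*)-\epsilon.\]
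As $p\ge2\kappa$ by \eqref{p-cond}, combining this with \eqref{W1} gives $\mu+p\lambda\ge\kappa-O(\epsilon)$.

In both cases, letting $\epsilon\to0$ contradicts Proposition \ref{setup}.
\end{proof}

\end{document}
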